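\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbf H}
\newcommand{\KK}{\mathbf K}
\newcommand{\BB}{\mathbf B}
\newcommand{\TT}{\mathbf T}
\newcommand{\A}{\mathcal A}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\HF}{\mathrm{HF}}

\begin{document}

\title[The Conley conjecture for correspondences]{The Conley conjecture for\\ Hamiltonian correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a homological vanishing theorem for iterated Hamiltonian correspondences of a closed symplectically aspherical manifold, and deduce that every such correspondence has infinitely many non-iterated periodic orbits. No non-degeneracy is assumed, and the Hamiltonian only needs to be $C^1$. In particular, the Conley conjecture holds for $C^1$ Hamiltonians.
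\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Lagrangian correspondence on a symplectic manifold $(M,\omega)$ is a Lagrangian submanifold $L$ of $(M\times M,(-\omega)\oplus\omega)$. It defines a multivalued dynamical system, whose orbits are the sequences $\{z_j\}$ with $(z_j,z_{j+1})\in L$ for all $j$. The correspondence is called Hamiltonian when it is the image of the diagonal under a Hamiltonian isotopy of $M\times M$. The graph of a Hamiltonian diffeomorphism is an example. Another one is given, on the torus $\T^{2n}$, by the equations
\begin{equation}\label{e:euler}
q_{j+1}=q_j+\partial_pF(q_{j+1},p_j),\qquad
p_{j+1}=p_j-\partial_qF(q_{j+1},p_j),
\end{equation}
where $F$ is a smooth function on $\T^{2n}$. These define a map if $F$ is $C^2$-small, but in general they do not. In this paper we study the multiplicity of periodic orbits of Hamiltonian correspondences. The manifold $M$ will always be closed, connected, of dimension $2n\geq2$, and symplectically aspherical, meaning that $\omega$ and $c_1(TM)$ vanish on $\pi_2(M)$.

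In 1984 Conley conjectured that every Hamiltonian diffeomorphism of a torus has infinitely many periodic orbits. Salamon and Zehnder \cite{SZ} proved this on all aspherical manifolds, under a weak non-degeneracy assumption. Surfaces were treated by Franks and Handel \cite{FH}, and by Le Calvez \cite{LC}, whose theorem also covers homeomorphisms. In higher dimension the degenerate case was settled by Hingston \cite{Hi} for tori, and by Ginzburg \cite{Gi} for aspherical manifolds. Later work has considerably enlarged the class of manifolds. We refer to the survey \cite{GG2} and, for recent progress, to Bai, Shelukhin, Wilkins and Xu \cite{BSWX}.

In dimension greater than two, these results concern diffeomorphisms, and their proofs rest on the linearized flow. Two facts are used throughout: the index of the iterates of an orbit grows linearly up to a bounded error, and their local homology stays bounded \cite{GG1}. The second fact is false for correspondences. As we show in Section~\ref{s:index}, the nullity of an isolated orbit can grow linearly under iteration, and its local homology exponentially. A similar obstacle arises for Hamiltonians of class $C^1$, for which there is no linearized flow at all.

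The question whether the Conley conjecture extends to correspondences is not ours. We remember it from the circle of Ginzburg and G\"urel, together with a positive answer under a weak non-degeneracy assumption, but we are unable to give a precise reference. Grace's extension of the mean index to linear relations \cite{Gr} goes in the same direction. We know of no result that covers degenerate correspondences.

Our argument has a parallel in Mazzucchelli's work on convex billiards \cite{Ma}, which adapts an argument of Bangert and Klingenberg \cite{Ban,BK} to cyclic sequences of points. If there were only finitely many periodic orbits, a homology class that exists in every period would have to be carried by the iterates of a single orbit. A long iterate, however, consists of many identical blocks. Each block can be moved off the critical level, and the total gain eventually exceeds the bounded cost of closing up the sequence. Hence the class vanishes near that level, a contradiction. In \cite{Ma}, Morse index estimates and the persistence of local homology are needed to pass from one period to another. Our proof has a similar scheme and a block-by-block vanishing, but we prove the latter in a form that needs neither of these two ingredients.

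Our main result is as follows. The precise definition of periodic orbit is given in Section~\ref{s:prelim}. When $H$ is smooth, a $k$-periodic orbit is just a $k$-periodic orbit of the correspondence generated by $H$, and it is non-iterated when its minimal period is $k$.

\begin{thm}\label{t:main}
Let $(M,\omega)$ be a closed symplectically aspherical manifold, and let $H:[0,1]\times M\times M\to\R$ be a continuous function whose differential along $M\times M$ exists and is continuous. Then one or both of the following hold:
\begin{itemize}
\item[(i)] $H$ has infinitely many contractible $1$-periodic orbits;
\item[(ii)] for every sufficiently large prime $p$, $H$ has a contractible non-iterated $p$-periodic orbit.
\end{itemize}
In particular, every Hamiltonian correspondence of $M$ has infinitely many non-iterated periodic orbits.
\end{thm}

Ginzburg's theorem is the case in which $H$ is smooth and independent of the first factor of $M\times M$. We do not use it, and so we obtain a new proof of it. The following special cases seem to be new as well.

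\begin{cor}\label{c:C1}
Let $K:\R/\Z\times M\to\R$ be of class $C^1$. If the equation $\dot z=X_K(t,z)$ has finitely many contractible $1$-periodic solutions, then for every sufficiently large prime $p$ it has a contractible solution of minimal integer period $p$.
\end{cor}

\begin{cor}\label{c:euler}
For every $\Z^{2n}$-periodic function $F\in C^1(\R^{2n})$, the system \eqref{e:euler} has infinitely many periodic solutions in $\R^{2n}$ that are distinct up to integer translations and shifts of the index.
\end{cor}

Some assumption on $M$ is necessary, because of the irrational rotations of $S^2$. The irrational translations of tori show that the Hamiltonian assumption cannot be dropped either.

Let us record the origin of the ideas that we use. Spectral invariants, and their application to periodic points, are due to Viterbo \cite{Vi} and Schwarz \cite{Sc}. For smooth diffeomorphisms, the relation between the Conley conjecture and the strict subadditivity of these invariants, or the nilpotency of the local product, is studied in \cite{GG3,Ci}. Lemma~\ref{l:displace} is the familiar displacement argument, see \cite{Os}. The telescoping in Proposition~\ref{p:vanish} is close to estimates of Entov and Polterovich \cite{EP}. The Floer complexes below are a simple case of those of Wehrheim and Woodward \cite{WW}, and the unfolding of chords into loops also appears in \cite{AFS}.

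\subsection{Organization of the paper}
Section~\ref{s:prelim} sets up periodic orbits and their action. Section~\ref{s:iter} contains the iteration theory. There we first show how the classical theory fails (subsection~\ref{s:index}), then construct a subadditive spectral invariant (subsection~\ref{s:spectral}), and finally prove the vanishing theorem (subsection~\ref{s:vanish}). Theorem~\ref{t:main} and its corollaries are proved in Section~\ref{s:proof}.

\section{Preliminaries}\label{s:prelim}

We equip $M\times M$ with $\Omega=(-\omega)\oplus\omega$, and write its points as $(x,y)$. On every symplectic manifold, Hamiltonian vector fields are defined with the sign convention $\Omega(X_H,\cdot)=-dH$. A function $H$ as in Theorem~\ref{t:main} will be called a \textbf{letter}.

An \textbf{arc} of $H$ is a solution $\gamma=(x,y):[0,1]\to M\times M$ of
\[
\dot\gamma=X_H(t,\gamma),\qquad x(0)=y(0).
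\]
We call $x(1)$ its \textbf{source} and $y(1)$ its \textbf{target}. By running first along $x$ backwards and then along $y$, we obtain a path $\hat\gamma$ in $M$ from the source to the target. If $H$ is smooth, the map $\gamma\mapsto\gamma(1)$ is a bijection from the set of arcs onto the correspondence generated by $H$.

A \textbf{word} is a finite non-empty sequence of letters $\HH=(H_0,\dots,H_{k-1})$. Juxtaposition of words denotes concatenation. An \textbf{orbit} of $\HH$ is a sequence $\boldsymbol\gamma=(\gamma_0,\dots,\gamma_{k-1})$ such that, for every $j\in\Z_k$, $\gamma_j$ is an arc of $H_j$ whose target is the source of $\gamma_{j+1}$. The paths $\hat\gamma_j$ then form a loop in $M$, and the orbit is \textbf{contractible} if this loop is. In that case its \textbf{action} is
\begin{equation}\label{e:action}
\A_\HH(\boldsymbol\gamma)=-\int_{D}w^*\omega+\sum_{j\in\Z_k}\int_0^1H_j(t,\gamma_j(t))\,dt,
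\end{equation}
where $w:D\to M$ is a disk bounded by the loop. By asphericity, the choice of $w$ is irrelevant. The set of actions of the contractible orbits is the \textbf{spectrum} $\Spec(\HH)$.

Formula \eqref{e:action} makes sense for all sequences of paths $\gamma_j$ that satisfy the same matching conditions and form a contractible loop. Its first variation is
\begin{equation}\label{e:variation}
d\A_\HH(\boldsymbol\gamma)\boldsymbol\xi=\sum_{j\in\Z_k}\int_0^1\Omega(\dot\gamma_j-X_{H_j},\xi_j)\,dt,
\end{equation}
so the contractible orbits are its critical points.

A \textbf{$k$-periodic orbit} of a letter $H$ is an orbit of the word $H^{\times k}=(H,\dots,H)$ of length $k$. It is \textbf{iterated} if it is obtained by repeating a $d$-periodic orbit with $d<k$. Repeating a contractible orbit $m$ times multiplies its action by $m$.

Every $G\in C^\infty(M)$ will be regarded as the letter $(t,x,y)\mapsto G(y)$. If $\phi_G^t$ is the Hamiltonian flow of $G$ on $M$, the arcs of this letter are $t\mapsto(z,\phi_G^t(z))$. Such an arc has source $z$ and target $\phi_G^1(z)$, and it contributes $G(z)$ to the sum in \eqref{e:action}. In particular, the arcs of the letter $0$ are constant. A \textbf{padding} of a word is any word obtained from it by inserting some number of letters $0$, possibly none. Padding does not change the contractible orbits or their actions.

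We say that a sequence of words $\HH^\nu$ of length $k$ \textbf{converges} to $\HH$ if the norms $\|H^\nu_j(t,\cdot)\|_{C^1}$ are uniformly bounded and
\[
\int_0^1\|H_j^\nu(t,\cdot)-H_j(t,\cdot)\|_{C^1}\,dt\to0,\qquad\forall j\in\Z_k.
\]
Every word is a limit of words whose letters are smooth and vanish for $t$ near $0$ and $1$.

\begin{lem}\label{l:compact}
Let $\HH^\nu$ converge to $\HH$, and let $\boldsymbol\gamma^\nu$ be a contractible orbit of $\HH^\nu$. Then a subsequence of $\boldsymbol\gamma^\nu$ converges uniformly to a contractible orbit of $\HH$, and the actions converge along it. In particular, every spectrum is compact.
\end{lem}

\begin{proof}
The arcs are equi-Lipschitz, so a subsequence converges uniformly. Embed $M\times M$ in a Euclidean space and pass to the limit in the integral form of the equation. This shows that the limit is an orbit of $\HH$. The associated loops have bounded length and converge uniformly. Hence they are eventually joined to the limit loop by cylinders of short geodesics, whose areas tend to zero. This gives both the contractibility of the limit and the convergence of the actions.
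\end{proof}

\begin{lem}\label{l:sard}
If the letters of $\HH$ are smooth, then $\Spec(\HH)$ has measure zero.
\end{lem}

\begin{proof}
For $a\in M^k$, let $\gamma_j^a$ be the arc of $H_j$ with $\gamma_j^a(0)=(a_j,a_j)$. Let $Z\subset M^k$ be the compact set of those $a$ that give contractible orbits. For $a$ in a small neighborhood of $Z$, join the target of each $\gamma_j^a$ to the source of $\gamma_{j+1}^a$ by a short geodesic. This yields a contractible loop, and the right hand side of \eqref{e:action}, with $w$ bounded by this loop, is a smooth function $f(a)$.

At a point of $Z$ the added geodesics are constant, and so they do not contribute to the first variation of $f$. By \eqref{e:variation}, $df$ vanishes on $Z$. Since $\Spec(\HH)=f(Z)$, the claim follows from Sard's theorem.
\end{proof}

\section{Iteration theory for Hamiltonian correspondences}\label{s:iter}

\subsection{Nullity and local homology of iterated orbits}\label{s:index}

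This subsection is not needed for the proofs. Its purpose is to show why the methods of \cite{Hi,Gi}, and the index theory of \cite{Ma}, do not apply.

Let $M=\T^{2n}$ with $\omega=\sum dp_i\wedge dq_i$, and write $x=(q,p)$ and $y=(Q,P)$. Along the arcs of the letter $H=F(Q,p)$, the coordinates $Q$ and $p$ are constant, while $\dot q=-\partial_pF$ and $\dot P=-\partial_qF$. Hence the orbits of $H$ are the solutions of \eqref{e:euler}. The contractible $k$-periodic ones are the critical points of the discrete action
\[
\sum_{j\in\Z_k}\bigl(F(q_{j+1},p_j)-\langle p_j,q_{j+1}-q_j\rangle\bigr).
\]

Now take $n=2$, and suppose that $F(q,p)=-\frac12|q-p|^2-V(q)$ near the origin, where $V(u,v)=u^3-3uv^2$ is the monkey saddle. Near the origin the discrete action becomes
\[
-\sum_{j\in\Z_k}\bigl(\tfrac12|p_j-q_j|^2+V(q_j)\bigr).
\]
For every $k$, the origin is an isolated critical point of this function. Its nullity is $2k$ and, by the K\"unneth formula, its local homology has dimension $2^k$. For a smooth diffeomorphism, both quantities would be bounded independently of $k$.

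\subsection{Spectral invariants of concatenated words}\label{s:spectral}

The next proposition contains all the Floer theory that we need.

\begin{prop}\label{p:spectral}
One can assign a real number $c(\HH)$ to every word $\HH$ in such a way that:
\begin{itemize}
\item[(i)] $c(\HH)\in\Spec(\HH)$;
\item[(ii)] if $\HH$ and $\KK$ have the same length, then
\[
c(\KK)\leq c(\HH)+\sum_j\int_0^1\max_{M\times M}\bigl(K_j(t,\cdot)-H_j(t,\cdot)\bigr)\,dt;
\]
\item[(iii)] $c(\HH\KK)\leq c(\HH)+c(\KK)$ for all words $\HH$ and $\KK$.
\end{itemize}
\end{prop}

By (i), $c(0,\dots,0)=0$. By (ii), $c$ is continuous along convergent sequences of words, and adding a constant to one letter adds the same constant to $c$.

The proof uses the standard transversality, compactness and gluing results for Floer's equation with Lagrangian boundary conditions in the absence of bubbling \cite{Fl,FHS,Oh}. It also uses the following theorem \cite{PSS,Sc}. On a closed symplectically aspherical manifold, the Floer homology of the contractible orbits of a non-degenerate periodic Hamiltonian is isomorphic to the singular homology of the manifold, and the pair-of-pants product corresponds to the intersection product. All coefficients are in $\Z_2$, and we disregard gradings.

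\begin{proof}[Proof of Proposition~\ref{p:spectral}]
\emph{Step 1: the Floer complex.}
In $X_k=(M\times M)^k$ consider the closed Lagrangian submanifolds
\[
A_k=\{x_j=y_j\ \ \forall j\in\Z_k\},\qquad
C_k=\{y_j=x_{j+1}\ \ \forall j\in\Z_k\}.
\]
The orbits of a word $\HH$ of length $k$ are the chords from $A_k$ to $C_k$ of the Hamiltonian $\sum_jH_j(t,x_j,y_j)$, whose vector field we denote by $X_\HH$.

We call $\HH$ \emph{admissible} if its letters are smooth, vanish for $t$ near $0$ and $1$, and the time-one map of $X_\HH$ carries $A_k$ to a submanifold transverse to $C_k$. Every word is a limit of admissible words. Indeed, once the letters are smooth and vanish near the ends, we can compose the flow of each of them with a member of a finite-dimensional family of Hamiltonian flows that move every point of $M\times M$ in every direction, and apply the parametric transversality theorem.

Fix an $\omega$-compatible almost complex structure $J_0$ on $M$. We use families $J_t$ of compatible almost complex structures on $X_k$ that equal $((-J_0)\oplus J_0)^{\oplus k}$ for $t$ near $0$ and $1$. Floer's equation for $u:\R\times[0,1]\to X_k$ is
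\begin{equation}\label{e:floer}
\partial_su+J(\partial_tu-X_\HH)=0,\qquad u(s,0)\in A_k,\quad u(s,1)\in C_k.
\end{equation}
A map $u=(x_j,y_j)_{j\in\Z_k}$ with these boundary conditions unfolds to a cylinder $v:\R\times\R/2k\Z\to M$, defined by
\[
v(s,2j+1-t)=x_j(s,t),\qquad v(s,2j+1+t)=y_j(s,t).
\]
If $u$ solves \eqref{e:floer}, then $v$ is $J_0$-holomorphic near the seams $\R\times\{i\}$, $i\in\Z_{2k}$.

In the same way, a disk in $X_k$ with boundary on $A_k$ or on $C_k$ unfolds to $k$ spheres in $M$, and so it has zero symplectic area. Hence neither disks nor spheres can bubble off. The paths from $A_k$ to $C_k$ that unfold to contractible loops form a connected component of the path space. On this component the action is real valued, and the energy of a solution of \eqref{e:floer} equals the drop of the action along it.

For admissible $\HH$ and generic $J_t$, we therefore have the usual Floer complex $\CF(\HH)$. It is generated by the contractible orbits, and its differential decreases the action. For admissible words $\HH$ and $\KK$ of the same length, the linear homotopy defines a continuation map $\CF(\HH)\to\CF(\KK)$. It induces an isomorphism in homology, and it raises the action by at most the sum that appears in (ii).

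Suppose that every letter is \emph{split}, i.e.\ the sum of a function of $(t,x)$ and a function of $(t,y)$, and that $J_t$ is a direct sum of structures on the $2k$ copies of $M$. Then \eqref{e:floer} is the ordinary Floer equation for $v$, with a $2k$-periodic Hamiltonian on $M$. By continuation to such data, $\HF(\HH)\cong H_*(M;\Z_2)\neq0$ for every admissible $\HH$.

\emph{Step 2: the product.}
Let $\HH$ and $\KK$ have lengths $k$ and $l$, and assume that $\HH$, $\KK$ and $\HH\KK$ are admissible. Assume also that
\begin{equation}\label{e:generic}
\text{no chord of $X_{\HH\KK}$ from $A_{k+l}$ ends in $(C_k\times C_l)\cap C_{k+l}$.}
\end{equation}
The intersection in \eqref{e:generic} is a submanifold of dimension $2n(k+l-1)$, which is less than half the dimension of $X_{k+l}$. So the perturbations of Step~1 achieve all these conditions at once.

Consider maps $u:\R\times[0,1]\to X_{k+l}$ such that
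\[
u(s,0)\in A_{k+l},\qquad
u(s,1)\in
\begin{cases}
C_k\times C_l&\text{if }s\leq0,\\
C_{k+l}&\text{if }s\geq0.
\end{cases}
\]
Take one copy of the strip for each of the $2(k+l)$ components of $u$, and glue these copies along their boundaries as the conditions above prescribe. The result is a pair of pants $\Sigma$, with negative ends of circumference $2k$ and $2l$, and a positive end of circumference $2(k+l)$. It is flat except for one cone point of angle $4\pi$, at which a square root provides a holomorphic chart. This is the model of the pair of pants used in \cite{AS}. The map $u$ unfolds to a map $v:\Sigma\to M$.

We impose on $u$ the differential equation in \eqref{e:floer}, with the vector field $X_{\HH\KK}$ and a family $J_{s,t}$ chosen as follows. It equals $((-J_0)\oplus J_0)^{\oplus(k+l)}$ for $t$ near $0$ and $1$. For $s\ll0$ it is the direct sum of the structures chosen for $\HH$ and $\KK$, and for $s\gg0$ it is the structure chosen for $\HH\KK$.

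Near the seams, and in particular near the cone point, the equation says that $v$ is $J_0$-holomorphic. Away from the seams it is Floer's equation in $X_{k+l}$, and on the ends it is the equation of Step~1. The jump of the boundary condition thus produces no new local problem, and the usual Fredholm, compactness and gluing theory applies. Bubbling is excluded as before.

By \eqref{e:generic}, no solution is independent of $s$. Hence $\partial_su\neq0$ on a dense open set, and a generic $J_{s,t}$ is regular. Counting the solutions of index zero, we obtain a chain map
\[
\Pi:\CF(\HH)\otimes\CF(\KK)\to\CF(\HH\KK).
\]
Let a solution have contractible orbits $\boldsymbol\alpha$ and $\boldsymbol\beta$ at the negative ends, and the orbit $\boldsymbol\gamma$ at the positive end. Attaching to $v$ two disks bounded by the loops of $\boldsymbol\alpha$ and $\boldsymbol\beta$, we obtain a disk bounded by the loop of $\boldsymbol\gamma$. So $\boldsymbol\gamma$ is contractible and, since the Hamiltonian does not depend on $s$,
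\begin{equation}\label{e:energy}
\A_\HH(\boldsymbol\alpha)+\A_\KK(\boldsymbol\beta)-\A_{\HH\KK}(\boldsymbol\gamma)
=\int_{\R\times[0,1]}|\partial_su|^2\,ds\,dt\geq0.
\end{equation}

The usual homotopy argument, with $s$-dependent Hamiltonians that vanish for $t$ near $0$ and $1$, shows that the map induced by $\Pi$ in homology commutes with the continuation isomorphisms. For split data, $v$ solves the ordinary Floer equation on $\Sigma$, and $\Pi$ is the ordinary pair-of-pants product. In homology this is the intersection product, which has a unit and is therefore onto. We conclude that
\begin{equation}\label{e:onto}
\Pi_*:\HF(\HH)\otimes\HF(\KK)\to\HF(\HH\KK)\ \text{ is surjective.}
\end{equation}

\emph{Step 3: the invariant.}
For admissible $\HH$, let $c(\HH)$ be the least $a\in\R$ such that every class in $\HF(\HH)$ is represented by a sum of orbits of action at most $a$. Since $\HF(\HH)\neq0$ and there are finitely many generators, $c(\HH)$ is the action of one of them. This is (i). The continuation maps show that $c(\HH)$ is independent of $J_t$ and satisfies (ii).

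Let $\HH$ and $\KK$ be as in Step~2. By \eqref{e:onto}, every class in $\HF(\HH\KK)$ is a sum of products of classes. The factors can be represented at the levels $c(\HH)$ and $c(\KK)$. By \eqref{e:energy}, their product is then represented at the level $c(\HH)+c(\KK)$. This is (iii).

Finally, (ii) allows us to extend $c$ to all words by approximation with admissible ones. Properties (ii) and (iii) pass to the limit, and so does (i), by Lemma~\ref{l:compact}.
\end{proof}

\subsection{Homological vanishing under iteration}\label{s:vanish}

By Proposition~\ref{p:spectral}(iii), the $m$-fold repetition of a word $\HH$ has spectral invariant at most $m\,c(\HH)$. This is the level at which the iterates of an orbit of action $c(\HH)$ lie. The main result of this subsection says that, when $\HH$ has finitely many contractible orbits, the whole homology can be pushed below that level by an amount that grows linearly in $m$. Equivalently, it vanishes in the quotient complex generated by the orbits above the lowered level. This is our counterpart of the vanishing principle in \cite[Section~3.3]{Ma}.

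\begin{prop}[Homological vanishing]\label{p:vanish}
Let $\HH$ be a word with finitely many contractible orbits. Then there are constants $\delta>0$ and $C\geq0$ such that, for every $m\in\N$, the word
\[
\HH^{\langle m\rangle}:=\underbrace{(0,\HH,0)\cdots(0,\HH,0)}_{m\text{ times}}\,(0,0,0)
\]
satisfies
\[
c(\HH^{\langle m\rangle})\leq m\,(c(\HH)-\delta)+C.
\]
\end{prop}

We need two lemmas. The first one lets us transfer a flow from a letter to the next.

\begin{lem}\label{l:slide}
Let $G\in C^\infty(M)$ and $a,b\in\R$. For $r\in\R$, let $\HH_r$ be a word in which two cyclically consecutive letters are $(a+r)G$ and $(b-r)G$, and whose other letters do not depend on $r$. Then $c(\HH_r)$ does not depend on $r$.
\end{lem}

\begin{proof}
By Proposition~\ref{p:spectral}(ii), we may approximate the other letters and assume that they are smooth. Two consecutive arcs of the distinguished letters lead from a point $z$ to $\phi_G^{a+b}(z)$, whatever the value of $r$. So the orbits of the words $\HH_r$ correspond bijectively to each other.

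As $r$ varies, the loop of an orbit only changes by a homotopy inside the flow line of $z$, and such a homotopy sweeps no area. Since $G$ is constant along its flow, the two arcs contribute $(a+b)G(z)$ to the sum in \eqref{e:action}. Thus $\Spec(\HH_r)$ is independent of $r$. The continuous function $r\mapsto c(\HH_r)$ takes values in this set, which has measure zero by Lemma~\ref{l:sard}. Hence it is constant.
\end{proof}

The second lemma will bound the cost of closing up a long word.

\begin{lem}\label{l:displace}
Let $U\subset M$ be open, and let $F,\chi\in C^\infty(M)$ be such that $\chi$ is supported in $U$ and $\phi_F^1(U)\cap U=\varnothing$. Then
\[
c(\lambda\chi,F,-F)\leq\max F-\min F,\qquad\forall\lambda\in\R.
\]
\end{lem}

\begin{proof}
The orbits of the word $(\lambda\chi,F)$ correspond to the fixed points $z$ of $\phi_F^1\circ\phi_\chi^\lambda$. The flow of $\chi$ preserves $U$, while $\phi_F^1$ displaces it, and so $z\notin U$. The first arc of the orbit is then constant, and $\chi(z)=0$. Hence $\Spec(\lambda\chi,F)$ is independent of $\lambda$.

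As in the previous proof, it follows that $c(\lambda\chi,F)=c(0,F)$. By Proposition~\ref{p:spectral}(ii), $c(0,F)\leq\max F$ and $c(-F)\leq-\min F$. Proposition~\ref{p:spectral}(iii) now gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:vanish}]
Let $P\subset M$ be the finite set of the targets of the last arcs of the contractible orbits of $\HH$. Take a smooth function on $M$ with no critical point in $P$. A small positive multiple $F$ of it satisfies $\phi_F^1(P)\cap P=\varnothing$, and so $\phi_F^1$ displaces an open neighborhood $U$ of $P$.

Choose $\chi\in C^\infty(M)$ supported in $U$ and equal to $1$ on an open neighborhood $V$ of $P$, and set
\[
G:=1-\chi.
\]
Thus $G$ vanishes on $V$ and equals $1$ outside $U$.

We first show that a single block can absorb a small multiple of $G$ at no cost. Namely, there is $\delta>0$ such that
\begin{equation}\label{e:block}
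c(0,\HH,\delta G)\leq c(\HH).
\end{equation}

To see this, we claim that for all small $s\geq0$ the last arc of every contractible orbit of $(0,\HH,sG)$ has its source in $V$. Otherwise we could let $s\to0$ and apply Lemma~\ref{l:compact}. This would give a contractible orbit of $(0,\HH,0)$ whose last arc has its source outside $V$, contrary to the definition of $P$.

Choose $\delta>0$ such that the claim holds for all $s\in[0,\delta]$. An arc of $sG$ with source in $V$ is constant, and it does not contribute to the action. Therefore
\[
\Spec(0,\HH,sG)\subset\Spec(\HH),\qquad\forall s\in[0,\delta].
\]
The set on the right is finite, so the continuous function $s\mapsto c(0,\HH,sG)$ is constant on $[0,\delta]$. Its value at $s=0$ is at most $c(0)+c(\HH)+c(0)=c(\HH)$. This proves \eqref{e:block}.

We now use this gain once in each of the $m$ blocks. Define the words
\begin{align*}
\BB_j&:=\bigl(-(j-1)\delta G,\ \HH,\ j\delta G\bigr),\qquad j=1,\dots,m,\\
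\TT&:=(-m\delta G,\ F,\ -F).
\end{align*}
The last and the first letter of $\BB_j$ are cyclically consecutive, and their sum is $\delta G$. By Lemma~\ref{l:slide} and \eqref{e:block},
\begin{equation}\label{e:Bj}
c(\BB_j)=c(0,\HH,\delta G)\leq c(\HH).
\end{equation}
Since $-m\delta G=-m\delta+m\delta\chi$, Lemma~\ref{l:displace} gives
\begin{equation}\label{e:T}
c(\TT)=-m\delta+c(m\delta\chi,F,-F)\leq-m\delta+C,
\end{equation}
where $C:=\max F-\min F$ is independent of $m$.

Finally, consider the concatenation $\BB_1\cdots\BB_m\TT$. Its first letter is $0$. Apart from this letter and the $m$ copies of $\HH$, it consists of the consecutive pairs $(j\delta G,-j\delta G)$ for $j=1,\dots,m$, and of the pair $(F,-F)$. By Lemma~\ref{l:slide}, each of these pairs can be replaced by $(0,0)$ without changing $c$. The resulting word is $\HH^{\langle m\rangle}$. Hence, by Proposition~\ref{p:spectral}(iii), \eqref{e:Bj} and \eqref{e:T},
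\[
c(\HH^{\langle m\rangle})
=c(\BB_1\cdots\BB_m\TT)
\leq\sum_{j=1}^mc(\BB_j)+c(\TT)
\leq m\,(c(\HH)-\delta)+C.\qedhere
\]
\end{proof}

\section{Proof of the main result}\label{s:proof}

Let $H$ be as in Theorem~\ref{t:main}. For $k\in\N$ we set
\[
a_k:=\inf\{c(\HH)\mid \HH\text{ is a padding of }H^{\times k}\}.
\]
All the paddings of $H^{\times k}$ have the same compact spectrum, and so $a_k\in\Spec(H^{\times k})$. Proposition~\ref{p:spectral}(ii) gives $a_k\geq k\min H$. A concatenation of paddings is a padding, and therefore Proposition~\ref{p:spectral}(iii) gives $a_{k+l}\leq a_k+a_l$. By Fekete's lemma,
\begin{equation}\label{e:fekete}
\bar a:=\lim_{k\to\infty}\frac{a_k}{k}=\inf_{k\in\N}\frac{a_k}{k}\in\R.
\end{equation}

Arguing by contradiction, we assume that both alternatives in Theorem~\ref{t:main} fail:
\begin{itemize}
\item[\textbf{(F1)}] $H$ has finitely many contractible $1$-periodic orbits;
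\item[\textbf{(F2)}] there is an infinite set $\mathbb P$ of primes such that, for $p\in\mathbb P$, every contractible $p$-periodic orbit of $H$ is iterated.
\end{itemize}

\begin{claim}\label{claim:1}
For every sufficiently large $p\in\mathbb P$, the word $H^{\times p}$ has finitely many contractible orbits, and $a_p=p\,\bar a$.
\end{claim}

\begin{proof}
By \textbf{(F2)} and since $p$ is prime, a contractible $p$-periodic orbit is the $p$-fold repetition of a $1$-periodic orbit. The loops of the $1$-periodic orbits have uniformly bounded length, and so they lie in finitely many free homotopy classes. For each non-trivial class there is at most one prime $p$ for which its $p$-th power is trivial.

Thus, for large $p\in\mathbb P$, the contractible $p$-periodic orbits are exactly the repetitions of the contractible $1$-periodic ones. By \textbf{(F1)} they are finite in number, and $a_p/p$ belongs to the finite set $\Spec(H)$. Since $a_p/p$ converges to $\bar a$, it is eventually equal to $\bar a$.
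\end{proof}

\begin{claim}\label{claim:2}
If $H^{\times k}$ has finitely many contractible orbits, then $a_k>k\,\bar a$.
\end{claim}

\begin{proof}
The spectrum of $H^{\times k}$ is finite, and so there is a padding $\HH$ of $H^{\times k}$ with $c(\HH)=a_k$. Let $\delta>0$ and $C$ be the constants that Proposition~\ref{p:vanish} provides for $\HH$. The word $\HH^{\langle m\rangle}$ is a padding of $H^{\times mk}$. Hence, by \eqref{e:fekete},
\[
mk\,\bar a\leq a_{mk}\leq c(\HH^{\langle m\rangle})\leq m\,(a_k-\delta)+C,\qquad\forall m\in\N.
\]
Dividing by $m$ and letting $m\to\infty$, we obtain $k\,\bar a\leq a_k-\delta$.
\end{proof}

For $k=p$ a large element of $\mathbb P$, the two claims contradict each other. This proves Theorem~\ref{t:main}.\qed

\begin{rem}
The proof of Claim~\ref{claim:2} does not use \textbf{(F1)} or \textbf{(F2)}. So, if $H$ has finitely many contractible orbits of each period, the mean actions $a_k/k$ converge to $\bar a$ without ever reaching it. In this case the mean actions of the contractible periodic orbits accumulate at $\bar a$ from above.
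\end{rem}

\begin{proof}[Proof of Corollary~\ref{c:C1}]
Apply Theorem~\ref{t:main} to $H(t,x,y)=K(t,y)$. In an arc of $H$, the component $x$ is constant and equal to $y(0)$, while $y$ solves $\dot y=X_K(t,y)$. Hence the $k$-periodic orbits of $H$ are the $k$-periodic solutions of this equation, cut into pieces of length one. Such an orbit is non-iterated exactly when the solution has minimal integer period $k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:euler}]
Apply Theorem~\ref{t:main} to the letter $H=F(Q,p)$ on $\T^{2n}\times\T^{2n}$. Along its arcs, $Q$ and $p$ are constant, $\dot q=-\partial_pF(Q,p)$ and $\dot P=-\partial_qF(Q,p)$. Therefore its contractible $k$-periodic orbits correspond bijectively to the $k$-periodic solutions of \eqref{e:euler} in $\R^{2n}$, taken modulo $\Z^{2n}$. Each alternative of the theorem provides infinitely many distinct solutions.
\end{proof}

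\begin{thebibliography}{BSWX}

\bibitem[AS]{AS} A.~Abbondandolo and M.~Schwarz, \emph{Floer homology of cotangent bundles and the loop product}, Geom. Topol. \textbf{14} (2010), 1569--1722.

\bibitem[AFS]{AFS} P.~Albers, U.~Frauenfelder and F.~Schlenk, \emph{An iterated graph construction and periodic orbits of Hamiltonian delay equations}, J. Differential Equations \textbf{266} (2019), 2466--2492.

\bibitem[BSWX]{BSWX} S.~Bai, E.~Shelukhin, N.~Wilkins and G.~Xu, \emph{Quantum Steenrod powers and Hamiltonian maps}, arXiv:2607.25960, 2026.

\bibitem[Ban]{Ban} V.~Bangert, \emph{Closed geodesics on complete surfaces}, Math. Ann. \textbf{251} (1980), 83--96.

\bibitem[BK]{BK} V.~Bangert and W.~Klingenberg, \emph{Homology generated by iterated closed geodesics}, Topology \textbf{22} (1983), 379--388.

\bibitem[Ci]{Ci} E.~\c{C}ineli, \emph{Conley conjecture and local Floer homology}, Arch. Math. \textbf{111} (2018), 647--656.

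\bibitem[EP]{EP} M.~Entov and L.~Polterovich, \emph{Quasi-states and symplectic intersections}, Comment. Math. Helv. \textbf{81} (2006), 75--99.

\bibitem[Fl]{Fl} A.~Floer, \emph{Morse theory for Lagrangian intersections}, J. Differential Geom. \textbf{28} (1988), 513--547.

\bibitem[FHS]{FHS} A.~Floer, H.~Hofer and D.~Salamon, \emph{Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. \textbf{80} (1995), 251--292.

\bibitem[FH]{FH} J.~Franks and M.~Handel, \emph{Periodic points of Hamiltonian surface diffeomorphisms}, Geom. Topol. \textbf{7} (2003), 713--756.

\bibitem[Gi]{Gi} V.~L. Ginzburg, \emph{The Conley conjecture}, Ann. of Math. \textbf{172} (2010), 1127--1180.

\bibitem[GG1]{GG1} V.~L. Ginzburg and B.~Z. G\"urel, \emph{Local Floer homology and the action gap}, J. Symplectic Geom. \textbf{8} (2010), 323--357.

\bibitem[GG2]{GG2} V.~L. Ginzburg and B.~Z. G\"urel, \emph{The Conley conjecture and beyond}, Arnold Math. J. \textbf{1} (2015), 299--337.

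\bibitem[GG3]{GG3} V.~L. Ginzburg and B.~Z. G\"urel, \emph{Conley conjecture revisited}, Int. Math. Res. Not. (2019), 761--798.

\bibitem[Gr]{Gr} M.~Grace, \emph{On the extension of the mean index to a large subset of linear canonical relations}, preprint, 2019.

\bibitem[Hi]{Hi} N.~Hingston, \emph{Subharmonic solutions of Hamiltonian equations on tori}, Ann. of Math. \textbf{170} (2009), 529--560.

\bibitem[LC]{LC} P.~Le~Calvez, \emph{Periodic orbits of Hamiltonian homeomorphisms of surfaces}, Duke Math. J. \textbf{133} (2006), 125--184.

\bibitem[Ma]{Ma} M.~Mazzucchelli, \emph{On the multiplicity of non-iterated periodic billiard trajectories}, Pacific J. Math. \textbf{252} (2011), 181--205.

\bibitem[Oh]{Oh} Y.-G. Oh, \emph{Symplectic topology and Floer homology}, vols.~1--2, Cambridge University Press, 2015.

\bibitem[Os]{Os} Y.~Ostrover, \emph{A comparison of Hofer's metrics on Hamiltonian diffeomorphisms and Lagrangian submanifolds}, Commun. Contemp. Math. \textbf{5} (2003), 803--811.

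\bibitem[PSS]{PSS} S.~Piunikhin, D.~Salamon and M.~Schwarz, \emph{Symplectic Floer--Donaldson theory and quantum cohomology}, in: Contact and symplectic geometry, Cambridge University Press, 1996, 171--200.

\bibitem[SZ]{SZ} D.~Salamon and E.~Zehnder, \emph{Morse theory for periodic solutions of Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. \textbf{45} (1992), 1303--1360.

\bibitem[Sc]{Sc} M.~Schwarz, \emph{On the action spectrum for closed symplectically aspherical manifolds}, Pacific J. Math. \textbf{193} (2000), 419--461.

\bibitem[Vi]{Vi} C.~Viterbo, \emph{Symplectic topology as the geometry of generating functions}, Math. Ann. \textbf{292} (1992), 685--710.

\bibitem[WW]{WW} K.~Wehrheim and C.~Woodward, \emph{Quilted Floer cohomology}, Geom. Topol. \textbf{14} (2010), 833--902.

\end{thebibliography}

\end{document}
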